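\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\Ng}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Pg}{\mathcal P}
\newcommand{\Tg}{\mathcal T}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Well-posedness of the triple-deck equations\\ in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

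\begin{document}
\maketitle

\begin{abstract}
We study the unsteady two-dimensional triple-deck system, with the subsonic
or the supersonic pressure law. Local solvability of the nonlinear subsonic
problem has so far required analytic data. We prove local well-posedness in
Sobolev spaces, with a finite loss of derivatives, for monotone data
satisfying a Penrose-type condition. The condition is open, and holds for
Couette flow and for strictly concave or convex profiles. The proof rests on
an Airy quasimode at the wall, which shows that the viscous modes of high
frequency are Wasow's damped modes.
\end{abstract}

\section{Introduction}

Consider the triple-deck system in $\X\times\R_+$, where $\X=\R$ or $\X=\T$,
\begin{equation}\label{eq:TD}
\begin{cases}
\partial_tu+u\partial_xu+v\partial_yu-\partial_y^2u+\partial_xp=0\,,\qquad
\partial_xu+\partial_yv=0\,,\\
u=v=0\ \text{ on } y=0\,,\qquad
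\lim_{y\to\infty}(u-y)=A(t,x)\,,\qquad u|_{t=0}=u_0\,.
\end{cases}
\end{equation}
The displacement $A$ is unknown. It determines the pressure by one of the laws
\begin{equation}\label{eq:law}
p=|\partial_x|A\quad\text{(subsonic)}\,,\qquad
p=-\partial_xA\quad\text{(supersonic)}\,.
\end{equation}
This is the classical model for the interaction of a boundary layer with the
outer flow \cite{St,Me}. Compared with Prandtl's equation it contains a term
$\partial_xp$ which costs two tangential derivatives of the unknown.

With a profile $U(y)$ we associate the function
\[
\Pg[U](c)=-c\int_0^\infty\frac{dy}{(U(y)-c)^2}\,,\qquad c\in\C\setminus\R\,.
\]
We assume that $u_0(x,0)=0$ and that
\begin{equation}\label{eq:hyp}
\inf_{x,y}\partial_yu_0>0\,,\qquad
\inf_{x}\ \inf_{\Im c>0}\big|\Pg[u_0(x,\cdot)](c)\big|>0\,.
\end{equation}

As long as $\partial_yu>0$ we may use Crocco's variable $\eta=u$ in place of
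$y$. Primes denote $\eta$-derivatives. Set
\[
h(t,x,\eta)=\frac1{\partial_yu}\,,\qquad E=-\partial_xp\,,\qquad
\Phi=h^{-2}h'-Eh\,,\qquad \rho[f]=\int_0^\infty f\,d\eta\,.
\]
Then $y=\int_0^\eta h$, the stream function is
$\int_0^\eta\tilde\eta h\,d\tilde\eta$, and $A=-\rho[h-1]$. By the chain rule,
\[
\int_0^\eta(\partial_th+\tilde\eta\,\partial_xh)\,d\tilde\eta-\Phi
=-h\,(\partial_tu+u\partial_xu+v\partial_yu-\partial_y^2u+\partial_xp)\,.
\]
Hence \eqref{eq:TD}--\eqref{eq:law} is equivalent to the
Vlasov--Fokker--Planck problem
\begin{equation}\label{eq:VFP}
\partial_th+\eta\partial_xh=\Phi'\,,\qquad \Phi|_{\eta=0}=0\,,\qquad
E=q\,\rho[h-1]\,.
\end{equation}
Here $q$ is the Fourier multiplier in $x$ with symbol $ik|k|$ (subsonic) or
$k^2$ (supersonic). In both cases $\Re q\ge0$ and $|q|=k^2$. Put
$\hat\varphi(\xi)=\int_0^\infty e^{-i\xi\eta}\varphi\,d\eta$. An integration
by parts gives, for $\Im c>0$,
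\begin{equation}\label{eq:P}
\Pg(c)=1-\int_0^\infty\frac{\eta h'}{\eta-c}\,d\eta
=1-i\int_0^\infty e^{ic\xi}\,\widehat{\eta h'}(\xi)\,d\xi\,.
\end{equation}

The first and last equations in \eqref{eq:VFP} determine recursively, from the
initial value $h_0$, the values $h_j,E_j,\Phi_j$ of
$\partial_t^jh,\partial_t^jE,\partial_t^j\Phi$ at $t=0$. We call the datum
\emph{compatible of order $n$} if $\Phi_j|_{\eta=0}=0$ for $0\le j\le n$.
These conditions are necessary for the solution to be regular up to $t=0$.

The behaviour near the wall is governed by the entire function
\[
A_0(z)=\int_{e^{i\pi/6}z}^{+\infty}\Ai(\xi)\,d\xi\,.
\]
We use the following theorem of Wasow \cite{Wa} (see also
\cite[Appendix A]{AH1}):
\begin{equation}\label{eq:wasow}
A_0(i\sigma)\ne0\qquad\text{whenever }\Re\sigma\le0\,.
\end{equation}

Let $H^s_\ell$ denote the space of functions whose derivatives of order at
most $s$ are square integrable after multiplication by $\jb y^\ell$ (or by
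$\jb\eta^\ell$). We prove the following.

\begin{theorem}\label{thm:main}
Let $s\ge11$ be an integer and $N=3s+27$. Let $u_0$ vanish at $y=0$, satisfy
$\partial_yu_0-1\in H^N_N(\X\times\R_+)$ and \eqref{eq:hyp}, and be compatible
of order $s+6$. Then, for either law in \eqref{eq:law}, there exists $T>0$
such that \eqref{eq:TD} has a unique solution with
\[
\partial_yu-1\in H^s_7\big((0,T)\times\X\times\R_+\big)\,.
\]
It satisfies \eqref{eq:hyp} at every $t\in[0,T]$. The time $T$ depends only on
$s$, on an upper bound for $\|\partial_yu_0-1\|_{H^N_N}$, and on lower bounds
for the infima in \eqref{eq:hyp}. Once these bounds are fixed, the map
$\partial_yu_0-1\mapsto\partial_yu-1$ is Lipschitz from $H^N_N$ to $H^s_7$.
\end{theorem}

No smallness is assumed. The loss of derivatives and of decay has not been
optimized.

\begin{remark}\label{rem:P}
Since $\eta h'$ vanishes at $0$, we have
$\|\widehat{\eta h'}\|_{L^1}\le C\|\eta h'\|_{H^1}$. By \eqref{eq:P}, $\Pg$ is
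therefore continuous on $\Im c\ge0$ and tends to $1$ at infinity, and the
second condition in \eqref{eq:hyp} is stable under perturbations of $\eta h'$
that are small in $H^1(\R_+)$. It holds for Couette flow, where $\Pg\equiv1$.

It also holds for each increasing profile with $U''\neq0$ on $(0,\infty)$.
Indeed, $h'$ then has a fixed sign, so $\Im\Pg\ne0$ if $\Im c>0$ or $c>0$,
while $\Pg(c)$ lies between $1$ and $h(0)$ if $c\le0$.

An open condition is needed in the nonlinear problem. At the wall
$\partial_y^2u=\partial_xp$, and $\partial_xp$ changes sign unless it vanishes
identically, so concavity itself cannot serve. The appendix shows that
compatible data of finite regularity are plentiful.
\end{remark}

For the subsonic law, Iyer and Vicol \cite{IV} proved local well-posedness for
data analytic in $x$. Dietert and G\'erard-Varet \cite{DG} found shear flows
whose linearization has growth rates proportional to $|k|$, so analyticity
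cannot be dropped without a structural assumption. Their modes come from
non-real zeros of $\Pg$, which \eqref{eq:hyp} excludes. This inviscid
dispersion relation appears in \cite{TC}. Its real zeros, the borderline case
that we leave undecided, occur in Smith's formal theory of break-up \cite{Sm}.

The closest result is that of G\'erard-Varet, Iyer and Maekawa \cite{GIM}, who
take up the question of lowering the regularity in \cite{IV}. They solve the
\emph{linearized} system about a concave shear flow in the Gevrey class $3/2$,
by estimating the resolvent for $\Re\lambda\gg|k|^{2/3}$. For the stationary
problem near Couette flow see \cite{IM}. We know of no earlier existence
theorem for the unsteady nonlinear system outside the analytic class.

To reach Sobolev regularity one must enter the region
$|\lambda|\lesssim|k|^{2/3}$, where shear and viscosity balance at the wall.
We take the idea for this from Almog and Helffer \cite{AH2}. For channel flows
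that are only locally of Couette type, they build an Airy quasimode from the
wall shear alone, reduce the no-slip condition to the vanishing of its
integral, and estimate the outer region separately. They thus obtain
Orr--Sommerfeld eigenvalues from the zeros of $A_0$. In \eqref{eq:VFP} the
relation $\rho=E/q$ imposes the same integral constraint at high frequency. We
show that the map $E\mapsto\rho$ has, to leading order, a symbol which is the
product of an Airy factor and of $\Pg$. By \eqref{eq:wasow} and \eqref{eq:hyp}
this symbol is elliptic.

Some other ingredients are borrowed as well. Crocco's variables are the basis
of Oleinik's theory of Prandtl's equation \cite{OS}. The use of a Penrose
condition to invert a pseudodifferential equation for a singular field is due
to Han-Kwan and Rousset \cite{HR}. Lemma \ref{lem:avg} is a velocity averaging
lemma in the spirit of \cite{GLPS}, and the exponential weight in time is used
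as in Kreiss \cite{Kr}.

The paper is organized as follows. In Section 2 we construct the quasimode and
compute its integral. Section 3 contains an elementary symbolic calculus and an
estimate for the equation satisfied by the displacement. In Section 4 we study
a Schr\"odinger operator with prescribed flux and invert the map
$E\mapsto\rho$. Theorem \ref{thm:main} is proved in Section 5.

\section{Quasimode construction}

Write $z=(t,x)\in\R\times\X$ and $\Tg=\partial_t+\gamma+\eta\partial_x$, where
$\gamma\ge1$. Up to Section 5.2 we deal with the linear problem
\begin{subequations}\label{eq:LP}
\begin{gather}
\Tg f=(af'+bf-Eh+G)'\,,\qquad (af'+bf-Eh+G)|_{\eta=0}=-\beta\,,\label{eq:LPa}\\
E=q\,\rho[f]\,.\label{eq:LPb}
\end{gather}
\end{subequations}
The unknowns are $f(z,\eta)$ and $E(z)$, the sources are $G(z,\eta)$ and
$\beta(z)$, and $a,b,h$ are given real functions of $(z,\eta)$.

Let $\A^n=\C+H^n(\X)+H^n(\R\times\X)$. For $n\ge2$ this is a Banach algebra
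of functions of $z$, stable under composition with smooth functions. We assume
that for some $K$, for all $\eta\ge0$, $0\le l\le3$ and $c\notin\R$,
\begin{equation}\label{eq:H}
\begin{gathered}
\jb\eta^7\|\partial_\eta^l(h-1)\|_{\A^7}+\|a\|_{\A^7}+\|a'\|_{\A^7}
+\|b\|_{\A^7}\le K\,,\\
a\ge K^{-1}\,,\qquad |\Pg(z,c)|\ge K^{-1}\,.
\end{gathered}
\end{equation}
Here $\Pg$ is defined by the first formula in \eqref{eq:P}. Through Section
5.1, all constants depend on $K$ only. We put
$B(z)=\rho[1-h]=\int_0^\infty\eta h'\,d\eta$.

The variable dual to $z$ is $\zeta=(\tau,k)$. We identify a function of
$\zeta$ with its Fourier multiplier, and set
\begin{gather*}
\lambda=\gamma+i\tau\,,\qquad \mu=(|\lambda|+|k|^{2/3})^{1/2}\,,\qquad
Z=|\lambda|+|k|\,,\qquad \varpi=1+\frac{k^2}Z\,,\\
\lambda_*=\lambda+\frac{|k|^{4/3}}{\lambda+|k|^{2/3}}\,,\qquad
d(\eta)=|\lambda+ik\eta|+|k|^{2/3}\,.
\end{gather*}
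Since $X^2+X+1$ has no root with $\Re X\ge0$, we have
$|\lambda_*|\approx\mu^2$. If $|k|\ge|\lambda|$ then $\varpi\approx Z$, and
otherwise $\mu^2\approx Z\approx|\lambda|$. It follows that
\begin{equation}\label{eq:rel}
\mu^2\lesssim Z\lesssim\mu^3\,,\qquad
\mu^{-2}+|k|\mu^{-3}\lesssim\varpi/Z\lesssim1\,.
\end{equation}

We denote by $\|\cdot\|$ the norm of $L^2(\R\times\X)$. We write
$|\varphi|_\ell=\|\jb\eta^\ell\varphi\|_{L^2(\R_+)}$, and $\|\cdot\|_\ell$ for
the corresponding norm in $(z,\eta)$. For a symbol $\mathsf b(z,\zeta)$,
$\Op(\mathsf b)$ is the operator mapping $e^{iz\cdot\zeta}$ to
$\mathsf b(z,\zeta)e^{iz\cdot\zeta}$. We set
$[\mathsf b]_n(\zeta)=\|\mathsf b(\cdot,\zeta)\|_{\A^n}$, and write
$\mathsf b=\OO_n(P)$ if $[\mathsf b]_n\le CP$. As a symbol, $\Pg$ stands for
$\Pg(z,i\lambda/k)$, and for $1$ if $k=0$.

\paragraph{Some heuristics.}
This paragraph only motivates the construction. Freeze $z$ and drop $b$, $G$
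and $\beta$. The flux $Eh(0)$ creates an Airy layer of width $\mu^{-1}$. Let
$M$ be the integral of such a layer per unit flux. Outside the layer
$f\approx-Eh'/(\lambda+ik\eta)$. Adding the two contributions suggests that
$\rho[f]\approx-M\Pg E$, and hence the dispersion relation
\[
1+qM\Pg=0\,.
\]
For $|\lambda|\ll k^2$ it reduces to $M\Pg=0$. The zeros of $M$ are the wall
eigenvalues of \cite{Wa,AH2}, and those of $\Pg$ are inviscid modes. For
$|\lambda|\gtrsim k^2$ it reduces to $\lambda+q+ikB=O(1)$, which allows only
bounded growth rates.

\paragraph{Two model profiles.}
For a constant $a>0$ let $\Psi$ be the decaying solution of
\[
(\lambda+ik\eta)\Psi-a\Psi''=0\,,\qquad -a\Psi'(0)=1\,,
\]
and let $M=\rho[\Psi]$. We also use the Scorer function
\[
\chi(\eta)=\int_0^\infty e^{-(\lambda+ik\eta)\sigma-ak^2\sigma^3/3}\,d\sigma\,,
\qquad\text{which solves}\qquad (\lambda+ik\eta)\chi-a\chi''=1\,.
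\]

\begin{lemma}\label{lem:airy}
For $a$ in a compact subset of $(0,\infty)$ there exist $C,c_0>0$ such that
\begin{gather}
|\chi|\le Cd^{-1}\,,\qquad|\chi'|\le C|k|d^{-2}\,,\label{eq:chi}\\
\mu|\Psi|+|\Psi'|\le Ce^{-c_0\mu\eta}\,,\qquad
|\lambda M-1|\le C|k|\mu^{-3}\,.\label{eq:Psi}
\end{gather}
Every $a$-derivative of $\chi,\chi',\Psi,\Psi',\lambda M-1$ obeys the same
bound. Moreover, $M$ and its $a$-derivatives extend continuously to
$\{\Re\lambda\ge0,\ (\lambda,k)\ne0\}$, and
\begin{equation}\label{eq:M}
|M|\ge c_0\mu^{-2}\,.
\end{equation}
\end{lemma}

\begin{proof}
We prove the upper bounds and the continuity for $a$ in a small complex
neighbourhood of the compact set. Cauchy's formula then covers the
$a$-derivatives.

In the integral defining $\chi$, rotate the ray by $\pm\pi/12$, with the sign
opposite to that of $\tau+k\eta$. The integrand is then bounded by
$Ce^{-c_0d|\sigma|}$, which gives \eqref{eq:chi}.

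If $k=0$, then $\Psi=(a\lambda)^{-1/2}e^{-(\lambda/a)^{1/2}\eta}$ and
$M=1/\lambda$. By conjugation it remains to treat $k>0$. Set
\[
\xi=a^{-1/3}(ik)^{-2/3}(\lambda+ik\eta)\,,\qquad
Q=-\Big(\frac{ik}a\Big)^{1/3}\frac{\Ai'(\xi)}{\Ai(\xi)}\,,\qquad
\text{so that}\quad\Psi=\frac{e^{-\int_0^\eta Q}}{aQ(0)}\,.
\]
For $\Re\lambda\ge0$ we have $|\arg\xi|\le11\pi/12$. In this sector $\Ai$ and
$\Ai'$ do not vanish, and $-\Ai'/\Ai=\xi^{1/2}+O(\jb\xi^{-1})$
\cite[\S10.4]{AS}. Thus $|Q|\approx d^{1/2}$. Furthermore
$\Re Q\ge c_0d^{1/2}$, except on an interval of length $Ck^{-1/3}$ on which
$|Q|\le Ck^{1/3}$.

Next, $d\ge\mu^2/2$ outside $\{|\lambda|/2<k\eta<3|\lambda|/2\}$, and this set
fills at most two thirds of any interval $(0,\eta)$. Hence
$\Re\int_0^\eta Q\ge c_0\mu\eta-C$. As $d\le\mu^2(1+\mu\eta)$, the first bound
in \eqref{eq:Psi} follows. Integrating the equation gives
$\lambda M-1=-ik\rho[\eta\Psi]$, and hence the second.

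As $k\to0$ we have $Q\to(\lambda/a)^{1/2}$, so $M$ is continuous by dominated
convergence. For $k>0$ and real $a$,
\[
M=-\frac{A_0(-i\tilde\lambda)}
{a^{1/3}(ik)^{2/3}\Ai'(e^{-i\pi/3}\tilde\lambda)}\,,\qquad
\tilde\lambda=\lambda(ak^2)^{-1/3}\,,
\]
and this is not zero by \eqref{eq:wasow}. Finally, $\mu^2M$ is invariant under
$(\lambda,k)\mapsto(\delta^2\lambda,\delta^3k)$. Compactness of
$\{\Re\lambda\ge0,\ \mu=1\}$ yields \eqref{eq:M}.
\end{proof}

We record two bounds on $d$:
\begin{equation}\label{eq:d}
|d^{-1}|_{-1}\le CZ^{-5/6}\le C\mu^{-3/2}\,,\qquad
d^{-1}\le C\jb\eta^2\,\varpi/Z\,.
\end{equation}
For $|k|\ge|\lambda|$ they follow from $|d^{-1}|_0\le C|k|^{-5/6}$ and
$d\ge1$. For $|k|\le|\lambda|$, first apply
$d^{-1}\le|\lambda|^{-1}(1+|k|\eta\,d^{-1})$, once for the first bound and
twice for the second.

\paragraph{Construction of the quasimode.}
Let $\eta_c(\zeta)\ge0$ minimize $|\lambda+ik\eta|$ on $[0,\infty)$, with
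$\eta_c=0$ if $k=0$. Then $|k||\eta-\eta_c|\le d$. From now on $\chi$ is taken
with viscosity $a_c=a(z,\eta_c)$, and $\Psi$ and $M$ with viscosity
$a(0)=a(z,0)$. The quasimode is the symbol
\begin{equation}\label{eq:quasi}
\mathsf f=-h'\chi-\kappa\Psi\,,\qquad
\kappa=h(0)+a_c\,(h'\chi'-h''\chi)|_{\eta=0}\,.
\end{equation}
With $\varepsilon=\min(\mu^{-1},\varpi/Z)$, we get from \eqref{eq:chi} and
\eqref{eq:rel} that
\begin{equation}\label{eq:kappa}
\kappa=h(0)+\OO_7(\varepsilon)\,.
\end{equation}
The errors are expressed by
\begin{gather*}
\mathsf r=(\partial_t+\eta\partial_x)\mathsf f-a_ch'''\chi\,,\qquad
\mathsf R=\int_\eta^\infty\mathsf r\,,\\
\mathsf g=(a-a_c)h'\chi'+(a+a_c)h''\chi+(a-a(0))\kappa\Psi'-b\,\mathsf f-\mathsf R\,.
\end{gather*}

\begin{lemma}\label{lem:quasi}
The function $\Op(\mathsf f)E$ solves \eqref{eq:LPa} with
$G=\Op(\mathsf g)E$ and $\beta=\Op(\mathsf R(0))E$. Furthermore,
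\begin{equation}\label{eq:err}
\big|[\mathsf f]_6\big|_4+\big|[\mathsf g]_6\big|_4\le C\mu^{-3/2}\,,\qquad
\big|[\mathsf f']_6\big|_4\le C\,,\qquad
[\mathsf R(0)]_6\le C\min(\mu^{-3/2},\varpi/Z)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf F=-h-a_c(h'\chi'-h''\chi)-\kappa a(0)\Psi'$. The choice of
$\kappa$ gives $\mathsf F(0)=0$. The equations for $\chi$ and $\Psi$ give
$(\lambda+ik\eta)\mathsf f=\mathsf F'-a_ch'''\chi$. Hence
$\Tg\Op(\mathsf f)=\Op((\mathsf F-\mathsf R)')$. Since
$\mathsf F-\mathsf R=a\mathsf f'+b\mathsf f-h+\mathsf g$, the first claim
follows.

By \eqref{eq:H} we have $|k|[a-a_c]_7\le Kd$ and $[a-a(0)]_7\le K\eta$. Lemma
\ref{lem:airy} then gives, with a smaller $c_0$,
\[
[\mathsf f]_7+[\mathsf r]_6+[\mathsf g+\mathsf R]_7\le
C\big(\jb\eta^{-6}d^{-1}+\mu^{-1}e^{-c_0\mu\eta}\big)\,,\qquad
[\mathsf f']_7\le C\jb\eta^{-7}\,.
\]
By \eqref{eq:d} and \eqref{eq:rel}, the first majorant has $|\cdot|_5$ norm at
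most $C\mu^{-3/2}$ and integral at most $C\varpi/Z$. We conclude with Hardy's
inequality
$|\int_\eta^\infty\varphi|_4+|\rho[\varphi]|\le C|\varphi|_5$.
\end{proof}

We next compute the integral of the quasimode. Set
\[
\mathsf m=-\rho[\mathsf f]\,,\qquad\mathsf s=\lambda_*\mathsf m\,,\qquad
\mathsf s_0=\lambda_*M\Pg\,.
\]

\begin{lemma}\label{lem:symbol}
It holds that $\mathsf s_0=\OO_7(1)$, $|\mathsf s_0|\ge c_0$, and
\begin{equation}\label{eq:s}
\mathsf s=\mathsf s_0+\OO_7(\gamma^{-1/4})\,,\qquad
\lambda_*-(\lambda+ikB)\,\mathsf s=\OO_7(\varpi)\,.
\end{equation}
Moreover, for every $R>0$, at a rate depending only on $K$ and $R$,
\begin{equation}\label{eq:slow}
\sup_{\zeta}\sup_{|j|\le R}
\|\mathsf s_0(\cdot,\zeta+j)-\mathsf s_0(\cdot,\zeta)\|_{\A^7}\to0
\qquad\text{as }\gamma\to\infty\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Moments of $h'\chi$.}
Let $\varphi_l=\eta^lh'$ and $I_l=\rho[\varphi_l\chi]$. For $1\le l\le3$ we
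have $\varphi_l(0)=0$, so two integrations by parts give
$\|\hat\varphi_l(\xi)\|_{\A^7}\le C\jb\xi^{-2}$. Now
\begin{equation}\label{eq:Il}
I_l=\int_0^\infty e^{-\lambda\sigma-a_ck^2\sigma^3/3}\hat\varphi_l(k\sigma)\,d\sigma\,,
\qquad
1-\Pg=ik\int_0^\infty e^{-\lambda\sigma}\hat\varphi_1(k\sigma)\,d\sigma\,.
\end{equation}
Consequently $kI_l=\OO_7(1)$ for $1\le l\le3$, $\Pg=\OO_7(1)$, and
\begin{equation}\label{eq:I1}
[ikI_1-1+\Pg]_7\le C|k|\int_0^\infty e^{-\gamma\sigma}
\frac{\min(1,k^2\sigma^3)}{k^2\sigma^2}\,d\sigma
\le C\min\Big(|k|^{-1/3},\frac{|k|}{\gamma^2}\Big)\le C\gamma^{-1/2}\,.
\end{equation}
Multiply the equation for $\chi$ by $\varphi_l$ and integrate. By
\eqref{eq:chi}, \eqref{eq:d} and \eqref{eq:rel},
\[
\rho[\varphi_l\chi'']=(\varphi_l'\chi-\varphi_l\chi')(0)+\rho[\varphi_l''\chi]
=\OO_7(\varepsilon)\,,\qquad0\le l\le2\,.
\]
Therefore
\begin{equation}\label{eq:rec}
\lambda I_0=1-h(0)-ikI_1+\OO_7(\varepsilon)\,,\quad
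\lambda I_1=B-ikI_2+\OO_7(\varepsilon)\,,\quad
\lambda I_2=\OO_7(1)\,.
\end{equation}

\emph{Step 2: Proof of \eqref{eq:s}.}
The bounds on $\mathsf s_0$ follow from Step 1, Lemma \ref{lem:airy} and
\eqref{eq:H}. Write
\[
\mathsf m=\kappa M+I_0=M(\kappa+\lambda I_0)+(1-\lambda M)I_0\,.
\]
By \eqref{eq:kappa}, \eqref{eq:I1} and \eqref{eq:rec},
$\kappa+\lambda I_0=\Pg+\OO_7(\gamma^{-1/2})$. By \eqref{eq:Psi} and
\eqref{eq:d}, the last term is
$\OO_7(|k|\mu^{-3}Z^{-5/6})=\OO_7(\mu^{-5/2})$. This proves the first part of
\eqref{eq:s}.

The second part is then immediate for $|k|\ge|\lambda|$, where
$\varpi\approx Z$. For $|k|\le|\lambda|$, we get from \eqref{eq:rec},
\eqref{eq:kappa}, \eqref{eq:Psi} and \eqref{eq:rel} that
\[
\lambda\mathsf m=1-ikB/\lambda+\OO_7(\varpi/Z)\,.
\]
Since $k^2/|\lambda|^2\le C\varpi/Z$, it follows that
$(\lambda+ikB)\mathsf m=1+\OO_7(\varpi/Z)$. It remains to multiply by
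$\lambda_*$.

\emph{Step 3: Proof of \eqref{eq:slow}.}
By Lemma \ref{lem:airy}, $\lambda_*M$ is a uniformly continuous $\A^7$-valued
function of $(\lambda/\mu^2,k/\mu^3)$. By \eqref{eq:Il}, for each sign of $k$,
$\Pg$ is H\"older continuous in $\lambda/|k|$ with values in $\A^7$. Since
$\partial_\xi\hat\varphi_1=-i\hat\varphi_2$, an integration by parts gives
$\Pg=1+\OO_7(|k/\lambda|)$. Thus $\Pg$ is a uniformly continuous function of
$(\lambda,k)/Z$. Both moduli of continuity depend only on $K$. A shift by
$|j|\le R$ changes either normalized frequency by at most $C_R/\gamma$.
\end{proof}

\section{Preliminaries}

\subsection{Symbolic calculus}

We call a positive function $w(\zeta)$ a \emph{weight} if, uniformly in
$\gamma$,
\[
w(\zeta+j)\le C\jb j^3w(\zeta)\,,\qquad
|\log w(\zeta+j)-\log w(\zeta)|\le C\gamma^{-1/2}\jb j\,.
\]
A shift by $j$ changes each of $\mu^2$, $Z$ and $\varpi$ by at most $C\jb j$.
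Moreover $\mu^2,Z\ge\gamma$, $\varpi\ge1$, and
$|\nabla\varpi|\le C|k|/Z\le C\gamma^{-1/2}\varpi$. Hence, for
$r\in\{0,\frac12\}$, the product of $Z^r$ with any one of $1$, $Z^{1/2}$,
$\mu^{3/2}$, $\varpi^{-1}$, $Z\varpi^{-1}$ is a weight. We need only these
weights and their truncations.

\begin{lemma}\label{lem:calc}
Let $w$ be a weight, $\mathsf b$ a symbol, and $a\in\A^6$. Then
\begin{gather}
\|w\Op(\mathsf b)E\|+\|w(\lambda_*\Op(\mathsf b)-\Op(\lambda_*\mathsf b))E\|
\le C\|w\,[\mathsf b]_6\,E\|\,,\label{eq:bdd}\\
\|w(aE)-a\,wE\|\le C\gamma^{-1/2}\|a\|_{\A^6}\|wE\|\,.\label{eq:comm}
\end{gather}
For large $\gamma$, $\Op(\mathsf s_0)$ is invertible on the space with norm
$\|w\,\cdot\|$, and its inverse is bounded uniformly in $\gamma$.
\end{lemma}

\begin{proof}
Fourier transform the three components of $\A^n$. This gives
$\mathsf b(z,\zeta)=\int e^{ij\cdot z}\mathsf b_j(\zeta)\,d\nu(j)$, where
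$\nu$ is the disjoint sum of a point mass at $0$, the Haar measure on
$\{\tau=0\}$, and the Haar measure on all frequencies. We have
\[
\int\jb j^{2n}|\mathsf b_j|^2\,d\nu\le C[\mathsf b]_n^2\,,\qquad
\int\jb j^{-4}\,d\nu<\infty\,.
\]
Let $\tilde E$ be the Fourier transform of $E$. That of $\Op(\mathsf b)E$ is
$\int(\mathsf b_j\tilde E)(\zeta-j)\,d\nu(j)$. The Cauchy--Schwarz inequality
in $j$ gives
\[
\|w\Op(\mathsf b)E\|^2\le
C\iint\jb j^{10}|\mathsf b_j(\zeta)|^2\,|w\tilde E(\zeta)|^2\,d\nu(j)\,d\zeta\,.
\]
The two commutators are treated in the same way, using
\[
|\lambda_*(\zeta+j)-\lambda_*(\zeta)|\le C\jb j\,,\qquad
|w(\zeta+j)-w(\zeta)|\le C\gamma^{-1/2}\jb j^4w(\zeta)\,.
\]

Let $(\mathsf b,\mathsf c)$ be $(\mathsf s_0,1/\mathsf s_0)$ or
$(1/\mathsf s_0,\mathsf s_0)$. Both symbols are $\OO_7(1)$ and satisfy
\eqref{eq:slow}. The operator $\Op(\mathsf b)\Op(\mathsf c)-I$ sends the
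frequency $\zeta$ to $\zeta+j+j'$ with amplitude
$(\mathsf b_{j'}(\zeta+j)-\mathsf b_{j'}(\zeta))\,\mathsf c_j(\zeta)$. By the
Cauchy--Schwarz inequality in $(j,j')$, the square of its norm is at most
\[
C\sup_\zeta\int\|\mathsf b(\cdot,\zeta+j)-\mathsf b(\cdot,\zeta)\|_{\A^5}^2\,
\jb j^{10}|\mathsf c_j(\zeta)|^2\,d\nu(j)\,.
\]
The part $|j|>R$ contributes at most $CR^{-2}$, and the part $|j|\le R$ tends
to $0$ by \eqref{eq:slow}. Neumann series now give a left and a right inverse.
\end{proof}

\subsection{An estimate for the displacement equation}

Let $L=\lambda+q+B\partial_x$. In the subsonic case this is a linearized
Benjamin--Ono operator, whose skew-symmetry was already exploited in
\cite{IV,GIM}.

\begin{lemma}\label{lem:L}
Let $w=Z^r$ with $r\in\{0,\frac12\}$, and let $\gamma$ be large. If
$w\varpi^{-1}F\in L^2$, then $LV=F$ has a unique solution $V\in L^2$, and
\begin{equation}\label{eq:L}
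\|wV\|\le C\gamma^{-1/2}\|w\varpi^{-1}F\|\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Re q\ge0$ and $B$ is real and Lipschitz, we have
$\Re\langle LV,V\rangle\ge(\gamma-C)\|V\|^2$ for smooth $V$. By Friedrichs'
lemma this holds whenever $V,LV\in L^2$, and the same is true of the adjoint.
Thus $L$ is invertible on $L^2$, with $\|L^{-1}\|\le2/\gamma$. As
$|k||w(\zeta+j)-w(\zeta)|\le C\jb jw(\zeta)$, the operator $wLw^{-1}-L$ is
bounded on $L^2$. Hence
\begin{equation}\label{eq:L0}
\|wL^{-1}F\|\le C\gamma^{-1}\|wF\|\,.
\end{equation}
Let $F_1$ be the part of $F$ with frequencies in $\{|\lambda|\le k^2/2\}$, and
let $F_2=F-F_1$. On this set $|\lambda+q|\ge k^2/2$, $|k|\ge\gamma^{1/2}$ and
$\varpi\le2|k|$. Off it, $\varpi\le3$. Therefore $V_1=(\lambda+q)^{-1}F_1$
satisfies
\[
\gamma^{1/2}\|wV_1\|+\|w\partial_xV_1\|+\|wF_2\|\le C\|w\varpi^{-1}F\|\,.
\]
The solution is $V=V_1+L^{-1}(F_2-B\partial_xV_1)$, and \eqref{eq:L} follows
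from \eqref{eq:L0}.
\end{proof}

\section{A Schr\"odinger operator with prescribed flux}

\subsection{Estimates at a fixed frequency}

\begin{lemma}\label{lem:avg}
Fix $\zeta$. Suppose that $(\lambda+ik\eta)f=\Phi'$ on $\R_+$, that
$\Phi(0)=-\beta$, and that $S=|f|_4+|f'|_4+|\Phi|_4$ is finite. Then
\begin{equation}\label{eq:avg}
|\rho[f]|\le C\big(\varpi Z^{-3/2}S+\mu^{-2}|\beta|\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
Set $\rho_l=\rho[\eta^lf]$ for $0\le l\le3$, so that $|\rho_l|\le CS$. In this
proof take $\chi$ and $\Psi$ with $a=1$, and let
$\tilde\chi=\chi+\chi'(0)\Psi$. Then
$(\lambda+ik\eta)\tilde\chi-\tilde\chi''=1$ and $\tilde\chi'(0)=0$. Hence
\[
\rho_l=\delta_{l0}\,\tilde\chi(0)\beta-\int_0^\infty(\eta^l\tilde\chi)'\,\Phi
+\int_0^\infty(\eta^lf)'\,\tilde\chi'\,.
\]
For $|k|\ge1$, Lemma \ref{lem:airy} gives
$\|\tilde\chi\|_{H^1}\le C|k|^{-1/2}$ and $|\tilde\chi(0)|\le C\mu^{-2}$. Thus
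\begin{equation}\label{eq:rhol}
|\rho_l|\le C\big(|k|^{-1/2}S+\delta_{l0}\,\mu^{-2}|\beta|\big)\,.
\end{equation}
This proves \eqref{eq:avg} when $|k|\ge|\lambda|$.

For $|k|\le|\lambda|$ we use the moment equations
\[
\lambda\rho_0+ik\rho_1=\beta\,,\qquad\lambda\rho_1+ik\rho_2=-\rho[\Phi]\,,\qquad
\lambda\rho_2+ik\rho_3=-2\rho[\eta\Phi]\,.
\]
The last one, with \eqref{eq:rhol} if $|k|\ge1$, gives
$|\rho_2|\le C|\lambda|^{-1/2}S$. The first two then give
\[
|\rho_0|\le|\lambda|^{-1}|\beta|+C\big(|k||\lambda|^{-2}+k^2|\lambda|^{-5/2}\big)S\,.
\]
Since $|k||\lambda|^{-1/2}\le1+k^2/|\lambda|\le C\varpi$, we obtain
\eqref{eq:avg}.
\end{proof}

\subsection{Variable coefficients}

Consider the problem
\begin{equation}\label{eq:FP}
\Tg f=\Phi'+F\,,\qquad\Phi=af'+bf+G\,,\qquad\Phi|_{\eta=0}=-\beta\,.
\end{equation}
It is understood in the weak form
$\langle\Tg f,\varphi\rangle+\langle\Phi,\varphi'\rangle
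=\langle F,\varphi\rangle+\langle\beta,\varphi|_{\eta=0}\rangle$, and so is
\eqref{eq:LPa}.

\begin{lemma}\label{lem:FP}
Let $\ell\in\{4,7\}$, let $w\ge1$ be a weight, and let $\gamma$ be large. If
the right-hand side below is finite, then \eqref{eq:FP} has a unique solution
with $f,f'\in L^2$, and
\begin{equation}\label{eq:FPest}
\|wf\|_\ell+\|wf'\|_\ell+\|w\Phi\|_\ell\le
C\big(\|wG\|_\ell+\|wF\|_\ell+\|w\beta\|\big)\,.
\end{equation}
For $w=1$ the solution operator is holomorphic in complex $\gamma$ with large
real part.
\end{lemma}

\begin{proof}
Let $w=1$. In the symbol $\gamma+i(\tau+k\eta)$ of $\Tg$, truncate the real
number $\tau+k\eta$ at $\pm n$. With test functions $\jb\eta^{2\ell}\varphi$,
the resulting form is bounded for the norm $\|f\|_\ell+\|f'\|_\ell$. It is
coercive, uniformly in $n$, once $\Re\gamma$ is large. The Lax--Milgram
solutions are holomorphic in $\gamma$ and satisfy \eqref{eq:FPest}. Any weak
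limit as $n\to\infty$ solves \eqref{eq:FP}.

For uniqueness, test the homogeneous problem with $\theta(\eta/R)^2\Pi_nf$,
where $\theta$ is a cutoff and $\Pi_n$ projects on $|\zeta|\le n$. Taking real
parts and letting $n\to\infty$, and then $R\to\infty$, gives $f=0$. The whole
sequence therefore converges, and the limit is holomorphic.

For a general weight put $w_n=\min(w,n)$. Then $w_nf$ solves \eqref{eq:FP}
with sources $w_nG+[w_n,a]f'+[w_n,b]f$, $w_nF$ and $w_n\beta$. By
\eqref{eq:comm} the commutators are absorbed for large $\gamma$. We conclude
by letting $n\to\infty$.
\end{proof}

Given $E\in L^2$, let $f_E$ solve \eqref{eq:LPa} without sources. This is
\eqref{eq:FP} with $G=E(1-h)$, $F=0$ and $\beta=-E$. Define
\[
\J E=-\lambda_*\rho[f_E]\,,\qquad\Ng=\lambda_*-(\lambda+B\partial_x)\J\,.
\]
The following is the central estimate of the paper.

\begin{proposition}\label{prop:J}
Let $w=Z^r$ with $r\in\{0,\frac12\}$, and let $\gamma$ be large. Then $\J$ is
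an isomorphism of $H^r(\R\times\X)$ with $\|w\J E\|\approx\|wE\|$, and
\begin{equation}\label{eq:J}
\|w\varpi^{-1}\Ng E\|+\|wZ^{1/2}f_E\|_4+\|wf_E'\|_4\le C\|wE\|\,.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:quasi} and uniqueness, $f_E=\Op(\mathsf f)E-f_1$. Here $f_1$
solves \eqref{eq:FP} with $G=\Op(\mathsf g)E$, $F=0$ and
$\beta=\beta_1:=\Op(\mathsf R(0))E$. Let $\Phi_1$ be its flux. Apply
\eqref{eq:bdd} for each $\eta$, then \eqref{eq:err}, and then Lemma
\ref{lem:FP} with the weight $w\mu^{3/2}$. This gives
\begin{equation}\label{eq:f1}
\|w\mu^{3/2}\Op(\mathsf f)E\|_4+\|w\mu^{3/2}(f_1,f_1',\Phi_1)\|_4\le C\|wE\|\,.
\end{equation}
As $Z^{1/2}\le C\mu^{3/2}$, the bound on $f_E$ in \eqref{eq:J} follows. The
bound on $f_E'$ is a direct application of Lemma \ref{lem:FP}.

Next, $\J=\Op(\mathsf s)+\J_1$, where
\[
\J_1E=\big(\lambda_*\Op(\mathsf m)-\Op(\lambda_*\mathsf m)\big)E+\lambda_*\rho[f_1]\,.
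\]
We claim that
\begin{equation}\label{eq:J1}
\gamma^{1/4}\|w\J_1E\|+\|wZ\varpi^{-1}\J_1E\|\le C\|wE\|\,.
\end{equation}
For the commutator this follows from \eqref{eq:bdd} and \eqref{eq:rel}, since
$\mathsf m=\OO_7(\mu^{-2})$. By Lemma \ref{lem:avg}, at each frequency
$\lambda_*\rho[f_1]$ is bounded by
\[
C\,\mu^{1/2}\varpi Z^{-3/2}\,(\mu^{3/2}S_1)+C|\beta_1|\,,\qquad
S_1=|f_1|_4+|f_1'|_4+|\Phi_1|_4\,.
\]
Here
$\mu^{1/2}\varpi Z^{-3/2}\le C\gamma^{-1/4}\varpi/Z\le C\gamma^{-1/4}$, so
\eqref{eq:f1} controls the first term. The second is controlled by
\eqref{eq:bdd} and the last bound in \eqref{eq:err}. This proves
\eqref{eq:J1}.

By \eqref{eq:s} and \eqref{eq:J1}, the norm of $\J-\Op(\mathsf s_0)$ is
$O(\gamma^{-1/4})$. Lemma \ref{lem:calc} therefore shows that $\J$ is
invertible, with uniform bounds. Finally,
\[
\Ng=\Op\big(\lambda_*-(\lambda+ikB)\mathsf s-(\partial_t+B\partial_x)\mathsf s\big)
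-(\lambda+B\partial_x)\J_1\,.
\]
The symbol is $\OO_6(\varpi)$ by Lemma \ref{lem:symbol}. The last term is
estimated by \eqref{eq:J1} together with
\begin{equation}\label{eq:first}
\|w\varpi^{-1}(\lambda+B\partial_x)V\|\le C\|wZ\varpi^{-1}V\|\,,
\end{equation}
which is a consequence of \eqref{eq:bdd}.
\end{proof}

\section{Existence of solutions}

\subsection{The linear problem}

\begin{proposition}\label{prop:lin}
Assume \eqref{eq:H}. There exist $\gamma_0$ and $C$, depending only on $K$,
with the following property. Let $\gamma\ge\gamma_0$ and $r\in\{0,\frac12\}$.
If the right-hand side below is finite, then \eqref{eq:LP} has a unique
solution with $f,f',E\in L^2$, and
\begin{equation}\label{eq:lin}
\|Z^rE\|+\|Z^rf'\|_4+\|Z^{r+1/2}f\|_4\le
C\big(\|Z^{r+1/2}G\|_4+\|Z^{r+1}\beta\|\big)\,.
\end{equation}
If $G$ and $\beta$ vanish for $t<t_1$, then so do $f$ and $E$.
\end{proposition}

\begin{proof}
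\emph{Step 1: Solvability.}
Let $w=Z^r$, and let $f_2$ solve \eqref{eq:FP} with the given $G,\beta$ and
with $F=0$. The solution of \eqref{eq:LPa} is $f=f_E+f_2$. Put
$g=\lambda_*\rho[f_2]$. Lemma \ref{lem:FP} with the weight $wZ^{1/2}$, and
Lemma \ref{lem:avg}, give
\begin{equation}\label{eq:g}
\|wZ^{1/2}(f_2,f_2')\|_4+\|wZ\varpi^{-1}g\|\le
C\big(\|wZ^{1/2}G\|_4+\|wZ\beta\|\big)\,.
\end{equation}
After multiplication by $\lambda_*$, \eqref{eq:LPb} reads
$\lambda_*E+q(\J E-g)=0$. Substituting $q=L-(\lambda+B\partial_x)$, this
becomes
\[
L(\J E-g)+\Ng E+(\lambda+B\partial_x)g=0\,.
\]
By Lemma \ref{lem:L}, for $E\in L^2$ it is equivalent to
\begin{equation}\label{eq:scalar}
(\J+L^{-1}\Ng)E=g-L^{-1}(\lambda+B\partial_x)g\,.
\end{equation}
By \eqref{eq:L} and \eqref{eq:J}, the norm of $L^{-1}\Ng$ is
$O(\gamma^{-1/2})$. The operator on the left is thus invertible, by
Proposition \ref{prop:J}. Using \eqref{eq:L}, \eqref{eq:first} and
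$\varpi\le CZ$, we get $\|wE\|\le C\|wZ\varpi^{-1}g\|$. Now \eqref{eq:lin}
follows from \eqref{eq:g} and \eqref{eq:J}.

\emph{Step 2: Causality.}
For $\Re\omega\ge0$, let $(f^\omega,E^\omega)$ solve \eqref{eq:LP} with
$\gamma+\omega$ in place of $\gamma$ and with sources
$e^{-\omega t}(G,\beta)$. Conjugation by $e^{it\Im\omega}$ reduces this to
Step 1. It also shows that $e^{\omega t}(f^\omega,E^\omega)$ does not depend
on $\Im\omega$.

The function spaces above do not depend on $\omega$. The operators $\J$, $\Ng$
and $(G,\beta)\mapsto g$ are locally bounded in $\omega$. They are weakly
holomorphic by Lemma \ref{lem:FP} and the formula for $\lambda_*$, and hence
holomorphic. So is $L^{-1}$, by the resolvent identity. The sources are
supported in $t\ge t_1$, so \eqref{eq:scalar} shows that
$(f^\omega,E^\omega)$ is holomorphic for $\Re\omega>0$ and continuous for
$\Re\omega\ge0$.

It follows that $e^{\omega t}(f^\omega,E^\omega)$ is constant, and equal to
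$(f,E)$. For real $\omega$, \eqref{eq:lin} with $r=0$ now gives
\[
\|e^{-\omega t}E\|+\|e^{-\omega t}f\|_4\le C_{G,\beta}\,(1+\omega)\,e^{-\omega t_1}\,.
\]
Letting $\omega\to\infty$ completes the proof.
\end{proof}

\subsection{Higher regularity}

From now on $\gamma\ge\gamma_0$ is fixed, and constants may depend on it. Let
$H^pL^2_4$ be the space with norm $\|Z^p\cdot\|_4$. For an integer $m\ge7$ set
\[
Y^m=H^{m+1}L^2_4\cap H^m_7(\R\times\X\times\R_+)\,.
\]
By Moser's inequalities, $Y^m$ is an algebra and is stable under composition
with smooth functions vanishing at $0$.

\begin{lemma}\label{lem:reg}
Assume \eqref{eq:H}. Suppose that each of $a$, $b$, $h-1$ is the sum of an
element of $Y^m$ and of a function with bounded derivatives up to order $m+2$.
For $h-1$, suppose that the latter function and these derivatives are
$O(\jb\eta^{-8})$. Then the solution of \eqref{eq:LP} satisfies
\begin{equation}\label{eq:reg}
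\|f\|_{Y^m}+\|E\|_{H^m}\le C\big(\|G\|_{Y^m}+\|\beta\|_{H^{m+2}}\big)\,,
\end{equation}
where $C$ depends on $m$, $K$, $\gamma$ and the norms of the summands.
\end{lemma}

\begin{proof}
We use two inductions. In each, the last derivative is first replaced by a
difference quotient. The differentiated unknown then belongs to the uniqueness
class, which justifies the estimates.

\emph{Step 1: Regularity for a given $E$.}
We claim that, for integers $0\le l\le m$,
\begin{equation}\label{eq:regFP}
\|(f,f')\|_{H^l_7}\le C\big(\|E\|_{H^l}+\|G\|_{H^l_7}+\|\beta\|_{H^l}\big)\,.
\end{equation}
The function $f$ solves \eqref{eq:FP} with sources $G+E(1-h)$ and $\beta-E$,
and $\|E(1-h)\|_{H^l_7}\le C\|E\|_{H^l}$. The case $l=0$ is thus Lemma
\ref{lem:FP}. Assume the claim for $l-1$. For $|\alpha|=l$, the usual
commutator estimate gives
\begin{equation}\label{eq:com1}
\|[\partial^\alpha,a]f'\|_7+\|[\partial^\alpha,b]f\|_7\le C\|(f,f')\|_{H^{l-1}_7}\,.
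\end{equation}
Derivatives in $z$ commute with $\Tg$, so Lemma \ref{lem:FP} bounds
$\partial_z^\alpha(f,f')$. With the induction hypothesis, this bounds $f$ in
$H^l_7$. On $\{\eta<2\}$, the equation
\[
af''=\Tg f-a'f'-(bf)'+Eh'-G'
\]
then bounds $f''$ in $H^{l-1}$, and so $f'$ in $H^l$.

Finally, let $\vartheta(\eta)$ vanish near $0$ and equal $1$ for $\eta\ge1$.
Apply any $\partial^\alpha$ with $|\alpha|=l$ to the equation for
$\vartheta f$. The terms containing $\vartheta'$ are already controlled. So is
$[\partial^\alpha,\eta\partial_x](\vartheta f)$, which is a multiple of a
derivative of order $l$ of $\vartheta f$. Lemma \ref{lem:FP} and
\eqref{eq:com1} give \eqref{eq:regFP}.

\emph{Step 2: Gain of half a derivative.}
Let $D$ be the sum of the norms on the right of \eqref{eq:reg}, and set
\[
S_p=\|E\|_{H^p}+\|f'\|_{H^pL^2_4}+\|f\|_{H^{p+1/2}L^2_4}\,.
\]
By \eqref{eq:lin}, $S_{1/2}\le CD$. Suppose that $S_p\le CD$, where $2p$ is an
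integer and $\frac12\le p\le m$. Write $p+\frac12=n+r$, with $n\ge1$ an
integer and $r\in\{0,\frac12\}$. For $|\alpha|=n$, the pair
$\partial_z^\alpha(f,E)$ solves \eqref{eq:LP} with sources
$\partial_z^\alpha\beta$ and
\[
\partial_z^\alpha G+[\partial_z^\alpha,a]f'+[\partial_z^\alpha,b]f
-[\partial_z^\alpha,h]E\,.
\]
Each commutator is a sum of terms
$\partial_z^{\alpha_1}v_1\,\partial_z^{\alpha_2}v_2$ with
$|\alpha_1|+|\alpha_2|+r+\frac12=p$. Here $v_1$ is a first $z$-derivative of a
coefficient and $v_2\in\{f',f,E\}$. The summands with bounded derivatives
contribute at most $CS_p$ to the norm in $H^{r+1/2}L^2_4$. For the summands in
$Y^m$, Young's inequality on the Fourier side gives, for each $\eta$,
\begin{multline*}
\|\partial_z^{\alpha_1}v_1\,\partial_z^{\alpha_2}v_2\|_{H^{r+1/2}}
\le C\|v_1\|_{H^2}\|v_2\|_{H^p}\\
+C\min\big(\|v_1\|_{H^{p+2}}\|v_2\|_{L^2},\ \|v_1\|_{H^p}\|v_2\|_{H^2}\big)\,.
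\end{multline*}
The function $\eta\mapsto\|v_1\|_{H^5}$ is bounded, and $v_1\in H^mL^2_4$. For
$p\le3$ we use the first entry of the minimum. For $p>3$ we use the second,
together with $\sup_\eta\|v_2\|_{H^2}\le CD$, which follows from $S_3\le CD$
and \eqref{eq:regFP} with $l=3$.

In both cases the commutators are at most $CD$ in $H^{r+1/2}L^2_4$, and
\eqref{eq:lin} gives $S_{p+1/2}\le CD$. We arrive at $S_{m+1/2}\le CD$.
Together with \eqref{eq:regFP} for $l=m$, this is \eqref{eq:reg}.
\end{proof}

\subsection{The nonlinear problem}

The fluxes of two pairs $(h,E)$ and $(\bar h,\bar E)$ are related by
\begin{equation}\label{eq:diff}
\begin{gathered}
\Phi-\bar\Phi=a(h-\bar h)'+b(h-\bar h)-(E-\bar E)h\,,\\a=h^{-2}\,,\qquad b=-\frac{h+\bar h}{h^2\bar h^2}\,\bar h'-\bar E\,.
\end{gathered}
\end{equation}

We also need a simple property of Crocco's change of variables. If
$\partial_yu-1\in H^n_\ell$, $n\ge4$, $\ell\ge2$ and $\inf\partial_yu>0$, then
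$u-y$ and its derivatives up to order $n-2$ are bounded. By the chain rule,
$h-1$ is then bounded in $H^{n-2}_\ell$, and depends on $\partial_yu-1$ in a
Lipschitz way in $H^{n-3}_\ell$. The same holds in the reverse direction.

\paragraph{Proof of Theorem \ref{thm:main}.}
Let $m=s+5$, so that $h_0-1\in H^{3m+9}_{3m+9}$ and $h_0$ is compatible of
order $m+1$. Fix $\theta\in C_c^\infty(-1,1)$ with $\theta=1$ on
$[-\frac12,\frac12]$. The constants below depend only on $s$ and on the bounds
listed in the theorem.

\emph{Step 1: An approximate solution.}
Each step of the recursion for $h_j$ costs two derivatives and one power of
$\eta$. Hence $h_j\in H^{m+5}_{10}$ for $1\le j\le m+2$. Set
\[
\bar h=h_0+\theta(t/t_0)\sum_{j=1}^{m+2}\frac{t^j}{j!}h_j\,,\qquad
\bar E=q\,\rho[\bar h-1]\,.
\]
By Remark \ref{rem:P}, we can fix $t_0>0$ so that $\bar h$ and the modulus of
its function $\Pg$ stay above half of their infima at $t=0$. Define
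\[
\bar G=\int_\eta^\infty(\partial_t\bar h+\tilde\eta\,\partial_x\bar h-\bar\Phi')\,d\tilde\eta\,,
\qquad\bar\beta=(\bar\Phi-\bar G)|_{\eta=0}\,.
\]
These are smooth functions of $t$ with values in $H^{m+3}_7$ and $H^{m+2}$. By
the definition of the $h_j$ and by compatibility, their $t$-derivatives of
order at most $m+1$ vanish at $t=0$. Consequently, for $T\le\frac12$, the
sources
\[
(G,\beta)=e^{-\gamma t}\,\mathbf 1_{t>0}\,\theta\Big(\frac t{2T}\Big)(\bar G,\bar\beta)
\]
satisfy $\|G\|_{Y^m}+\|\beta\|_{H^{m+2}}\le CT^{1/2}$.

\emph{Step 2: Iteration.}
Let $\mathcal B$ be the set of real functions $\tilde f$ that vanish for $t<0$
and satisfy $\|\tilde f\|_{Y^m}\le\delta$. For $\tilde f\in\mathcal B$ set
\[
h=\bar h+\theta(t)e^{\gamma t}\tilde f\,,
\]
and define $a,b$ by \eqref{eq:diff}. Choose $K$ so that \eqref{eq:H} holds
with $K/2$ when $\tilde f=0$. Then fix $\gamma=\gamma_0(K)$. Since $m\ge11$,
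we may next choose $\delta$ so small that $h$ has a positive lower bound and
\eqref{eq:H} holds for all $\tilde f\in\mathcal B$. The hypotheses of Lemma
\ref{lem:reg} then hold uniformly on $\mathcal B$.

Let $(f,e)$ be the solution of \eqref{eq:LP} with these coefficients and the
sources of Step 1. It is real by uniqueness, it vanishes for $t<0$, and
\[
\|f\|_{Y^m}+\|e\|_{H^m}\le CT^{1/2}\,.
\]
For small $T$, the map $\tilde f\mapsto f$ thus sends $\mathcal B$ into itself.

Consider two elements of $\mathcal B$, labelled $1$ and $2$. The difference of
the solutions satisfies \eqref{eq:LP} with the first set of coefficients, with
$\beta=0$, and with
\begin{equation}\label{eq:Gdiff}
G=(a^{(1)}-a^{(2)})\,\partial_\eta f^{(2)}+(b^{(1)}-b^{(2)})f^{(2)}
-e^{(2)}(h^{(1)}-h^{(2)})\,.
\end{equation}
Since $\partial_\eta f^{(2)}\in H^{m-1}_7\subset Y^{m-2}$, Lemma \ref{lem:reg}
at the order $m-2$ gives
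\[
\|f^{(1)}-f^{(2)}\|_{Y^{m-2}}\le
CT^{1/2}\|\tilde f^{(1)}-\tilde f^{(2)}\|_{Y^{m-2}}\,.
\]
By weak compactness, $\mathcal B$ is closed in $Y^{m-2}$. For small $T$ there
is therefore a fixed point. By \eqref{eq:diff} and the definitions of $\bar G$
and $\bar\beta$, the pair
$(h,E)=(\bar h+e^{\gamma t}f,\bar E+e^{\gamma t}e)$ solves \eqref{eq:VFP} on
$[0,T]$. Returning to the variable $y$, we obtain the required solution. It
satisfies \eqref{eq:hyp} by \eqref{eq:H}.

\emph{Step 3: Dependence on the data.}
For two data obeying the same bounds we may use the same
$t_0,K,\gamma,\delta,T$. The functions $\bar h,\bar E,G,\beta$ depend on $h_0$
in a Lipschitz way. The difference of the two fixed points solves
\eqref{eq:LP} with the source \eqref{eq:Gdiff} plus the difference of the
sources of Step 1. Hence
\[
\|f^{(1)}-f^{(2)}\|_{Y^{m-2}}\le
C\|h_0^{(1)}-h_0^{(2)}\|_{H^{3m+9}_{3m+9}}
+CT^{1/2}\|f^{(1)}-f^{(2)}\|_{Y^{m-2}}\,.
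\]
For small $T$ this gives Lipschitz dependence of $h$ in $H^{m-2}_7$, and so of
$\partial_yu$ in $H^{m-5}_7=H^s_7$.

\emph{Step 4: Uniqueness.}
Let $u^\sharp$ be another solution in the class of the theorem. Let $[0,t_1]$
be the largest interval on which $u^\sharp=u$, and suppose that $t_1<T$. Since
$\partial_t\partial_yu^\sharp$ is bounded, $\partial_yu^\sharp$ has a positive
lower bound on $[0,t_2]$ for some $t_2\in(t_1,T)$. On this interval $u^\sharp$
yields a solution $(h^\sharp,E^\sharp)$ of \eqref{eq:VFP}, with
$h^\sharp-1\in H^9_7$ and $E^\sharp\in H^7$.

Use \eqref{eq:diff} with $h^\sharp$ in place of $\bar h$. The coefficients $h$
and $a$ are defined for all $t$ by Step 2, and we extend $b$ in time by a
Sobolev extension operator. Then \eqref{eq:H} holds for some $K$, and we take
$\gamma\ge\gamma_0(K)$.

Pick $t_3\in(t_1,t_2)$ and a smooth $\vartheta(t)$ equal to $1$ for $t\le t_3$
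and to $0$ near and beyond $t_2$. The pair
$e^{-\gamma t}\vartheta\,(h-h^\sharp,E-E^\sharp)$, extended by zero, solves
\eqref{eq:LP} with
\[
G=-e^{-\gamma t}\,\partial_t\vartheta\int_\eta^\infty(h-h^\sharp)\,,\qquad
\beta=-G|_{\eta=0}\,.
\]
These sources vanish for $t<t_3$. By Proposition \ref{prop:lin}, $h=h^\sharp$
for $t<t_3$. This contradicts the choice of $t_1$ and proves Theorem
\ref{thm:main}. \qed

\appendix
\section{Compatible data of finite regularity}

The next lemma shows that compatibility places no restriction on a small
initial displacement, or on $h_0$ in $\{\eta>1\}$. In particular, Theorem
\ref{thm:main} applies to data that are not $C^\infty$ in $x$.

\begin{lemma}
Let $N\ge2n+6$. For every sufficiently small $f^0\in H^{N+1}_N(\X\times\R_+)$
there exists $f^1\in H^N$, supported in $\{\eta\le1\}$, such that
$\rho[f^1]=0$, $\|f^1\|_{H^N}\le C\|f^0\|_{H^{N+1}_N}$, and $h_0=1+f^0+f^1$ is
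compatible of order $n$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of $f\in H^N$ that are supported in
$\{\eta\le1\}$ and satisfy $\rho[\eta^lf]=0$ for $0\le l\le n$. For
$f^1\in\mathcal V$ we have $E_0=q\rho[f^0]\in H^{N-1}$. The recursion
$h_{j+1}=\Phi_j'-\eta\partial_xh_j$ gives
\[
E_{j+1}=-q\big(E_j+\Phi_j|_{\eta=0}+\rho[\eta\partial_xh_j]\big)\,.
\]
By induction, $h_j\in H^{N-2j}_{N-j}$ for $j\ge1$, and $E_j$ and
$\Phi_j|_{\eta=0}$ belong to $H^{N-2j-3/2}(\X)$. Thus
\[
(f^0,f^1)\mapsto(\Phi_j|_{\eta=0})_{0\le j\le n}
\]
is a smooth map from a neighbourhood of $0$ in $H^{N+1}_N\times\mathcal V$ to
$\prod_jH^{N-2j-3/2}(\X)$.

Its differential in $f^1$ at the origin has the components
\[
\varphi_j'(0)-q\rho[\varphi_j]\,,\qquad
\varphi_j=(\partial_\eta^2-\eta\partial_x)^jf^1\,.
\]
Integrate by parts in $\rho[\varphi_j]$ and use the vanishing moments. The
$j$-th component then equals $\partial_\eta^{2j+1}f^1(0)$ plus terms involving
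only traces of lower order. These traces can be prescribed freely in
$\mathcal V$: take a standard lifting supported in $\{\eta\le1\}$ and correct
its moments by functions supported in $\{\frac12<\eta<1\}$. The differential
is therefore triangular in the odd traces, and onto. The implicit function
theorem completes the proof.
\end{proof}

\end{document}
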